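# The Hodge–Tate comparison characterizes prismatic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any commutative ring. We classify the functors from smooth $A$-algebras to $E_\infty$-algebras over a $p$-nilpotent ring that satisfy the Hodge–Tate comparison modulo a nilpotent ideal. Their moduli stack is the completed filtered prismatization of $A$. It follows that prismatic cohomology is the universal deformation of de Rham cohomology, and that over a perfect prism it is determined by the Hodge–Tate comparison alone. We also determine which generalized $n$-series come from cohomology theories.

## 1. Introduction

Sulyma [Su] builds Tambara functors from two kinds of data. The first is a prism $(\Lambda,I)$, through the rings $\Lambda/I\phi(I)\cdots\phi^n(I)$. The second is a generalized $n$-series in the sense of Devalapurkar–Misterka [DM]. Both papers look for cohomology theories beyond the prismatic one. We address the underlying question: which $p$-adic cohomology theories of de Rham type exist at all?

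Fix a prime $p$, a ring $A$, and a ring $R$ in which $p$ is nilpotent. A *theory over $A$ with coefficients in $R$* is a functor $\mathcal H:\mathrm{Sm}_A\to\mathrm{CAlg}_R$ from smooth $A$-algebras to $E_\infty$-$R$-algebras. For an adic coefficient ring, a theory means a compatible system $(\mathcal H_j)$ modulo the powers of the ideal of definition.

**Definition.** A theory $\mathcal H$ is *Hodge–Tate* if there exist a ring map $A\to R$, an invertible $R$-module $L$, and an isomorphism of graded $R$-algebras, natural in $S$,
$$H^*(\mathcal H(S))\cong\bigoplus_{i\ge0}\Omega^i_{S/A}\otimes_AL^{-i}.$$
It is *formally Hodge–Tate* if $\mathcal H\otimes_RR/J$ is Hodge–Tate for some nilpotent ideal $J$.

No Frobenius, $\delta$-structure or filtration is assumed. Hodge, de Rham, crystalline, $A_{\rm inf}$-, $q$-de Rham and prismatic cohomology are all formally Hodge–Tate. So is every infinitesimal deformation of a formally Hodge–Tate theory.

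Let $A^{\hat{\mathcal N}}$ be the filtered prismatization of Drinfeld and Bhatt–Lurie, completed along its Rees parameter (see §2). It contains the prismatization $A^\Delta$ as an open substack. Each point $x\in A^{\hat{\mathcal N}}(R)$ defines a theory $\mathcal H_x$.

**Theorem A.** *The functor $x\mapsto\mathcal H_x$ is an equivalence from $A^{\hat{\mathcal N}}(R)$ to the $\infty$-groupoid of formally Hodge–Tate theories over $A$ with coefficients in $R$. It commutes with base change in $R$.*

**Theorem B (uniqueness).** *Let $(\Lambda,I)$ be a perfect prism and $A=\Lambda/I$. Let $\mathcal H$ be a theory over $A$ with coefficients in the $(p,I)$-adic ring $\Lambda$. Suppose that $H^*(\mathcal H_1(S))\cong\Omega^*_{S/A}\otimes_AA/p$ as graded $A/p$-algebras, naturally in $S$. Then $\mathcal H$ is uniquely isomorphic to prismatic cohomology.*

**Theorem C (universal deformation).** *Let $R\to R_0$ be a surjection with nilpotent kernel, and let $x_0\in A^\Delta(R_0)$. The space of deformations of $\mathcal H_{x_0}$ to $R$ is the groupoid of lifts of $x_0$ to $A^\Delta(R)$. This applies in particular to de Rham cohomology:*

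1. *If $A$ is perfectoid, de Rham cohomology deforms uniquely along every nilpotent thickening.*
2. *If $A=\mathbb Z$ and $(R,\mathfrak m)$ is Artinian local, the deformations of de Rham cohomology over $R/\mathfrak m$ form the quotient groupoid $[(p+W(\mathfrak m))/(1+W(\mathfrak m))]$.*

In §6 we decide when the de Rham complex of a generalized $n$-series is functorial (Theorem D). In particular, $q$-de Rham cohomology is unique, it has no analogue for formal groups of finite height at least two, and the $q$-Hodge complex is not an $E_\infty$-deformation of the Hodge cohomology functor.

### Previous results

- Bhatt–Lurie–Mathew [BLM, Theorem 10.1.2] characterized crystalline cohomology as the unique lift to $\mathbb Z_p$ of de Rham cohomology of smooth $\mathbb F_p$-algebras. Mondal [Mo1] extended this to all Artinian local coefficient rings with residue field $\mathbb F_p$. These results are the case $A=\mathbb F_p$ of Theorem C.
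- Bhatt–Scholze [BS, §18] proved that prismatic cohomology over a perfect prism has no nontrivial endomorphisms compatible with its Hodge–Tate structure map. Li–Mondal [LiM] computed the endomorphisms of de Rham cohomology.
- Lahoti–Manam [LaM] proved that the syntomification embeds fully faithfully in the moduli of $A$-algebra stacks. They also showed that an $A$-algebra stack lies in the image if its multiplicative monoid stack does.

The full faithfulness in Theorem A is close to the theorem of [LaM]. The new content is essential surjectivity: a condition on cohomology groups forces a theory to come from $A^{\hat{\mathcal N}}$. To my knowledge, this classification and the resulting deformation theorem in mixed characteristic were not known.

We use several existing ideas. Recovering a ring stack by adjunction is from [Mo2]. Gradings on module schemes are used in [Mo1] and [LaM], and [LaM] also uses graded Cartier duality and passes through perfect Witt vectors. Our key step is Proposition 3.4, which descends from perfect to ordinary Witt vectors using only functions of weight less than one.

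## 2. Preliminaries

Rings are discrete unless called animated or $E_\infty$. Degrees are cohomological. Tensor products of complexes are derived unless called termwise. Given a nilpotent ideal $J\subset R$, a bar denotes base change to $\bar R=R/J$. Sheaves are fpqc sheaves on discrete $R$-algebras, with the usual cardinality bound. A *ring stack* is a sheaf of animated rings.

Let $W$ be the scheme of $p$-typical Witt vectors, with ghost components $w_i$. The Frobenius $F:W\to W$ is faithfully flat. Its kernel is $\mathbb G_a^\sharp$, on which $W$ acts through $w_0:W\to W/VW=\mathbb G_a$ [Dr1, §3]. It follows that

$$\text{every $W$-linear map $F_*W\to W$ is $c\mapsto V(ac)$ for a unique $a\in W(R)$.}\tag{1}$$

For an invertible module $L$, put $L^\sharp=\operatorname{Spec}\Gamma(L^{-1})$, where $\Gamma$ denotes divided powers.

A *quasi-ideal* in a sheaf of rings $C$ is a linear map $\partial:M\to C$ with $\partial(m)m'=\partial(m')m$. Taking cones and fibres identifies quasi-ideals in $C$ with surjections from $C$ onto $1$-truncated ring stacks [Dr2, §3].

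A Witt vector $(\xi_0,\xi_1,\dots)$ is *distinguished* if $\xi_0$ is (topologically) nilpotent and $\xi_1$ is a unit. A *Cartier–Witt divisor* is a map from an invertible $W$-module to $W$ that is locally given by a distinguished vector. Every morphism of Cartier–Witt divisors is an isomorphism.

A *filtered Cartier–Witt divisor* is a $W$-linear map $\partial:M\to W$ fitting in a diagram with exact rows
$$\begin{array}{ccccccccc}0&\to&L^\sharp&\to&M&\to&F_*M'&\to&0\\&&\downarrow t&&\downarrow\partial&&\downarrow\xi\\0&\to&\mathbb G_a^\sharp&\to&W&\to&F_*W&\to&0,\end{array}$$
where $t:L\to R$ is linear and $\xi:M'\to W$ is a Cartier–Witt divisor. The diagram is determined by $\partial$, and $\partial$ is a quasi-ideal. See [Bh, §§5.1–5.3] for these facts.

A point $x\in A^{\hat{\mathcal N}}(R)$ is such a divisor with $t$ nilpotent, together with an $A$-algebra structure on the ring stack $\mathcal R_x=W/M$. The open substack where $M$ is invertible is $A^\Delta$. For a finitely generated polynomial $A$-algebra $P$, set
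$$\mathcal H_x(P)=R\Gamma\big(\operatorname{Map}_A(P,\mathcal R_x),\mathcal O\big),$$
and extend to smooth algebras by left Kan extension. The point attached to a bounded prism gives prismatic cohomology [BL]. The divisor $p:W\to W$ gives de Rham cohomology [Bh, Chapter 2].

**Lemma 2.1.** (a) *Reduction modulo $J$ detects equivalences and Tor-amplitude.*

(b) *Let $C^\bullet$ be a complex of flat $R$-modules in degrees $\ge0$. Suppose that the termwise product $C^\bullet\otimes E$ is exact in degrees $>n$ for every $\bar R$-module $E$. Then $\tau^{\le n}C^\bullet$ consists of flat modules, and the termwise product with any $R$-module computes the derived product.*

*Proof.* Every $R$-module has a finite filtration by $\bar R$-modules. This proves (a), and extends the hypothesis of (b) to all $R$-modules. For $i>n$, the map $\operatorname{coker}(C^{i-1}\to C^i)\to C^{i+1}$ is then universally injective, so its source is flat. Hence $\tau^{\le n}C^\bullet$ has flat terms, and $C^\bullet/\tau^{\le n}C^\bullet$ is a universally exact complex of flat modules. ∎

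**Lemma 2.2.** *Restriction and left Kan extension identify formally Hodge–Tate theories with functors on finitely generated polynomial $A$-algebras satisfying the same condition. The extension of such a functor to all animated $A$-algebras preserves colimits.*

*Proof.* Left Kan extend the Postnikov filtration of $\bar{\mathcal H}$ from polynomial algebras. On an animated algebra $S$ this gives an exhaustive, increasing, multiplicative filtration with graded pieces
$$\wedge^i\mathbb L_{S/A}\otimes_A\bar L^{-i}[-i],\qquad i\ge0.\tag{2}$$
For smooth $S$ we have $\wedge^i\mathbb L_{S/A}=\Omega^i_{S/A}$. The first assertion follows modulo $J$, and then over $R$ by Lemma 2.1(a).

On polynomial algebras the Künneth maps are equivalences, since this holds for differential forms. So the functor preserves finite coproducts, and its extension preserves colimits [Lu, 5.5.8.15]. ∎

**Proposition 2.3.** *The theory $\mathcal H_x$ commutes with base change. It is Hodge–Tate when $t=0$, and hence is always formally Hodge–Tate.*

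*Proof.* Suppose $t=0$, and locally trivialize $M'$. By (1), $\partial$ factors through a map $c\mapsto V(ac)$ on $F_*W$. Since $\xi=pa$ is distinguished, $a$ is a unit. Thus $\pi_0\mathcal R_x=\mathbb G_a$ and $\pi_1\mathcal R_x=L^\sharp$.

It follows that $\operatorname{Map}_A(P,\mathcal R_x)$ is a gerbe over $\operatorname{Spec}(P\otimes_AR)$ banded by $E^\sharp$, where $E=T_{P/A}\otimes_AL$. The higher direct images of $\mathcal O$ along such a gerbe are canonically $\wedge^*E^\vee$. Indeed, locally the gerbe is $BE^\sharp$, whose cohomology is $\operatorname{Ext}^*_{\operatorname{Sym}E}(\mathcal O,\mathcal O)$, and any two trivializations are locally isomorphic. This gives the Hodge–Tate isomorphism.

In general, $\mathcal H_x(A[z_1,\dots,z_n])$ is the Čech complex of $W^n\to\mathcal R_x^n$, which has flat terms. Take $J=t(L)$. The preceding calculation over the rings $\bar R\oplus E$, for $\bar R$-modules $E$, verifies the hypothesis of Lemma 2.1(b). Base change follows. ∎

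## 3. Weights

Let $\mathbb W=\varprojlim_FW$. Write $N$ for the kernel of the faithfully flat projection $\mathbb W\to W$, and $\theta:\mathbb W\to\mathbb G_a$ for its composite with $w_0$.

The monoid $\operatorname{Spec}R[\lambda^{1/p^\infty}]$ acts through Teichmüller representatives on every affine $\mathbb W$-module scheme $G$. This grades the Hopf algebra $\mathcal O(G)$ by *weights* in $\mathbb N[1/p]$. We have $\mathcal O(G)_0=R$, because $\lambda=0$ acts as zero. For a $W$-module the weights are integers.

We regard $\Gamma(E)$ as the coalgebra of symmetric tensors on $E$.

**Lemma 3.1.** *Let $C$ be an $\mathbb N[1/p]$-graded cocommutative coalgebra with $C_0=R$. Let $E$ be graded free or invertible, in positive weights. Then graded coalgebra maps $C\to\Gamma(E)$ correspond bijectively to graded linear maps $C\to E$.*

*Proof.* Let $\Delta^{(r)}:C_{>0}\to C_{>0}^{\otimes r}$ be the iterated reduced coproduct, and let $c$ be homogeneous. The first factors of $\Delta^{(2)}c$ have weights at least some $\varepsilon>0$. By coassociativity and symmetry, the same holds for every factor of $\Delta^{(r)}c$ when $r\ge2$. So $\Delta^{(r)}c=0$ for large $r$.

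The unique coalgebra map extending $f:C\to E$ is therefore given on $C_{>0}$ by the finite sum $c\mapsto\sum_{r\ge1}f^{\otimes r}\Delta^{(r)}c$. ∎

**Lemma 3.2.** *Let $M$ be an affine $W$-module scheme. A $W$-linear map $L^\sharp\to M$ is determined by the induced map $\mathcal O(M)_1\to L^{-1}$. If $\mathcal O(M)_1=L^{-1}$ is invertible, there is such a map inducing the identity in weight one.*

*Proof.* Lemma 3.1 gives uniqueness. It also gives a coalgebra map $\mathcal O(M)\to\Gamma(L^{-1})$ extending the identity. This map is multiplicative, because the two resulting coalgebra maps out of $\mathcal O(M)^{\otimes2}$ agree in weight one.

Linearity can likewise be checked in weight one. There $W$ acts through a weight-one function $\chi$ on $W$ with $\chi(1)=1$, so $\chi=w_0$. ∎

When $\mathcal O(G)$ is finite free in each weight, let $D(G)$ be its graded dual algebra.

**Lemma 3.3.** *Let $R$ be Artinian local. Then $D(W[F^m])$ is polynomial on generators of weights $1,p,\dots,p^{m-1}$. If $M$ is an extension of $F_*W$ by $\mathbb G_a^\sharp$, for example $M=W$, then $D(M)$ is polynomial on generators of weights $1,p,p^2,\dots$.*

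*Proof.* By flatness and Nakayama's lemma we may assume that $R$ is a field. The group $W[F^m]$ is an iterated extension of the $F_*^i\mathbb G_a^\sharp$ for $i<m$. The Hopf algebra of $F_*^i\mathbb G_a^\sharp$ has Poincaré series $(1-\lambda^{p^i})^{-1}$, and its primitives form a line in weight $p^i$.

Poincaré series multiply in extensions, and the functor of primitives $\operatorname{Hom}(-,\mathbb G_a)$ is left exact. Primitives are dual to the indecomposables of $D$. So $D(W[F^m])$ is generated by one element in each weight $p^i$ with $i<m$, and the Poincaré series shows that there are no relations.

The same argument applies to $M$ in weights below $p^m$, for each $m$, since its quotient $F_*^mW$ has no nonconstant functions in those weights. ∎

**Proposition 3.4.** *Let $\partial:K\to\mathbb W$ be a map of affine $\mathbb W$-module schemes inducing an isomorphism on functions of weight $<1$. Then the inclusion $N\to\mathbb W$ lifts uniquely to a $\mathbb W$-linear map $N\to K$.*

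*Proof.* We first show that $\mathcal O(N)\cong\Gamma(E)$ as a graded coalgebra, with $E$ free on generators of weights $p^{-1},p^{-2},\dots$. It suffices to work over $\mathbb Z/p^e$.

We have $N=\varprojlim_FW[F^m]$, with the weights of the $m$-th term divided by $p^m$. By Lemma 3.3, the dual $D_m$ of this term is polynomial on generators of weights $p^{-m},\dots,p^{-1}$. The maps $D_{m+1}\to D_m$ are surjective, because $F$ is faithfully flat. We may therefore choose the generators compatibly; the new generator maps to zero for weight reasons. Dualizing and taking the colimit proves the claim.

All weights of $E$ are less than one. By Lemma 3.1, graded coalgebra maps into $\mathcal O(N)$ are thus freely determined by linear data in weights $<1$. Hence $\mathcal O(\mathbb W)\to\mathcal O(N)$ extends uniquely along $\partial^*$ to a graded coalgebra map $\sigma:\mathcal O(K)\to\mathcal O(N)$.

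The two coalgebra maps $\mathcal O(K)^{\otimes2}\to\mathcal O(N)$ given by $\sigma(fg)$ and $\sigma(f)\sigma(g)$ agree on the image of $\mathcal O(\mathbb W)^{\otimes2}$. This image contains everything of weight $<1$, so they are equal. The same argument over an $R$-algebra $T$ shows that $\sigma$ commutes with each $a\in\mathbb W(T)$. ∎

## 4. Proof of Theorem A

Let $\mathcal H$ be Hodge–Tate modulo $J$, with line bundle $\bar L$. Extend it to animated $A$-algebras by Lemma 2.2, and put $B=\mathcal H(A[z])$.

For $C\in\mathrm{CAlg}_R$, let $\operatorname{Spec}C$ be the sheaf $T\mapsto\operatorname{Map}_R(C,T)$ on discrete $R$-algebras. Since $\mathcal H$ preserves colimits, $\mathcal R=\operatorname{Spec}B$ is an $A$-algebra stack, characterized by
$$\operatorname{Map}_A(S,\mathcal R(T))\simeq\operatorname{Map}_R(\mathcal H(S),T).$$
The maps $P\otimes_A\bar R=\tau^{\le0}\bar{\mathcal H}(P)\to\bar{\mathcal H}(P)$ define a map of $A$-algebra stacks $\epsilon:\bar{\mathcal R}\to\mathbb G_a$. In particular we have natural maps $\mathcal R(T)\to T/JT$.

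### Step 1. A map from perfect Witt vectors

**Lemma 4.1.** *If $S$ is a $p$-torsion-free ring with $S/p$ perfect, then $\operatorname{Map}(S,\mathcal R(T))\to\operatorname{Hom}(S,T/JT)$ is an equivalence.*

*Proof.* We have $\mathbb L_{S/\mathbb Z}/p=0$. By (2), the algebra $C=\mathcal H(S\otimes^{\mathbb L}_{\mathbb Z}A)$ satisfies $\bar C=S\otimes\bar R$. By Lemma 2.1(a), $C$ is a discrete flat $R$-algebra with $\mathbb L_{C/R}=0$. Therefore
$$\operatorname{Map}_R(C,T)=\operatorname{Hom}_R(C,T/JT)=\operatorname{Hom}(S,T/JT).\qquad∎$$

Each $\mathbb W(T)$ is a $\delta$-ring with bijective Frobenius. It is thus perfect modulo $p$, and $p$-torsion-free by [BS, Lemma 2.28]. The space of ring maps $\mathbb W\to\mathcal R$ is the end of the spaces $\operatorname{Map}(\mathbb W(T),\mathcal R(T'))$. So Lemma 4.1 shows that the space of ring maps
$$\rho:\mathbb W\to\mathcal R\quad\text{with}\quad\epsilon\bar\rho=\theta$$
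is contractible.

### Step 2. Flat covers

**Lemma 4.2.** *Let $B'\to C$ be a map in $\mathrm{CAlg}_R$, with $C$ discrete and flat over $R$. Suppose that $\bar B'$ has cohomology only in degrees $0$ and $1$, that $H^1(\bar B')$ is flat over $B_0=H^0(\bar B')$, and that $B_0\to\bar C$ is faithfully flat. Then $\operatorname{Spec}C\to\operatorname{Spec}B'$ is affine and faithfully flat, and for every $n$,*
$$B'^{\otimes n}\simeq R\Gamma((\operatorname{Spec}B')^n,\mathcal O).$$

*Proof.* Write $H^1=H^1(\bar B')$. The cofibre of $B_0\to\bar B'$ is $H^1[-1]$. For $\bar B'$-modules $X$ and $Y$, the bar construction over $B_0$ therefore gives $X\otimes_{\bar B'}Y$ an exhaustive increasing filtration with graded pieces
$$X\otimes_{B_0}(H^1)^{\otimes r}\otimes_{B_0}Y,\qquad r\ge0.\tag{3}$$

Let $U$ be the cofibre of $B'\to C$. As a $B_0$-module, $\bar U$ is an extension of $H^1$ by $\bar C/B_0$, so it is flat. For any map $B'\to T$ to a discrete ring, (3) and Lemma 2.1(a) show that $U\otimes_{B'}T$ is a flat $T$-module. Hence $C\otimes_{B'}T$ is discrete and faithfully flat over $T$. This proves the first assertion.

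It follows that $R\Gamma((\operatorname{Spec}B')^n,\mathcal O)$ is the totalization of the Amitsur complex of $B'^{\otimes n}\to C^{\otimes n}$. Let $U_n$ be the cofibre of this map. The fibre of $B'^{\otimes n}\to\operatorname{Tot}_{r-1}$ is $U_n^{\otimes r}[-r]$, with tensor powers over $B'^{\otimes n}$ [MNN, Proposition 2.14].

Now $U_n^{\otimes r}$ is a finite iterated extension of external products of powers $U^{\otimes_{B'}j}$ with $j\ge0$. By (3) these powers are flat over $R$ for $j>0$, and $B'$ itself has Tor-amplitude in $[0,1]$. So the fibre lies in degrees $\ge r$, and vanishes in the limit. ∎

Apply the lemma to $\rho$, using that $\theta$ is faithfully flat. We get $\mathcal R=\mathbb W/K$ for a quasi-ideal $K\to\mathbb W$, with $K$ flat and affine over $R$. We also get, for polynomial $P$,
$$\mathcal H(P)\simeq R\Gamma(\operatorname{Map}_A(P,\mathcal R),\mathcal O).\tag{4}$$
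The map (4) is the unit of the adjunction between $\operatorname{Spec}$ and $R\Gamma$. Hence **$\mathcal H\mapsto\mathcal R$ is fully faithful** on formally Hodge–Tate theories.

### Step 3. The ring stack modulo $J$

**Lemma 4.3.** *The map $\epsilon$ identifies $\pi_0\bar{\mathcal R}$ with $\mathbb G_a$, and $\pi_1\bar{\mathcal R}\cong\bar L^\sharp$ as a $\mathbb G_a$-module.*

*Proof.* The map $\epsilon$ is surjective because $\theta$ is. Its fibre over zero is $\operatorname{Spec}B'$, where $B'=\bar B\otimes_{\bar R[z]}\bar R$. This algebra has $H^0=\bar R$, $H^1=\bar L^{-1}dz$, and no other cohomology.

Apply Lemma 4.2 over $\bar R$ to the zero section. The fibre is the classifying stack of a flat affine group $G$, whose cohomology is $B'$. Thus $\pi_0\bar{\mathcal R}=\mathbb G_a$, and $G=\pi_1\bar{\mathcal R}$ is a $\mathbb G_a$-module.

Multiplication on $\bar{\mathcal R}$ is induced by $z\mapsto z_1z_2$, which sends $dz$ to $z_1dz_2+z_2dz_1$. Restrict the first variable to an affine point $a$, on which $dz_1$ vanishes. We see that $a$ acts on $H^1(B')$ by $\epsilon(a)$. So the primitives of $\mathcal O(G)$, which are $H^1(B')$, have weight one. Every function of weight one is primitive, so $\mathcal O(G)_1=\bar L^{-1}$.

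Lemma 3.2 now gives a map $\bar L^\sharp\to G$ that is an isomorphism in weights $\le1$. Let $C$ be the augmentation ideal of either Hopf algebra. Both groups have vanishing $H^1$ and $H^2$ in each weight $r\ge2$. The cobar complex therefore gives
$$C_r=\ker\big((C^{\otimes2})_r\to(C^{\otimes3})_r\big).$$
The right side involves only weights less than $r$. By induction the map is an isomorphism. ∎

### Step 4. Descent to ordinary Witt vectors

By Lemma 4.3, $\bar K\to\ker\theta$ is an $\bar L^\sharp$-torsor. Since $\mathcal O(\bar L^\sharp)$ has no weights strictly between $0$ and $1$, every function of weight $<1$ on $\bar K$ is invariant, and so descends to $\ker\theta$. Moreover, $\ker\theta$ is cut out of $\mathbb W$ by one function of weight one.

Thus $\mathcal O(\mathbb W)\to\mathcal O(K)$ is an isomorphism in weights $<1$ modulo $J$. By flatness the same holds over $R$. Proposition 3.4 gives a unique map of quasi-ideals $N\to K$, that is, a unique factorization of $\rho$ through $\mathbb W/N=W$. Consequently the space of ring maps
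$$\nu:W\to\mathcal R\quad\text{with}\quad\epsilon\bar\nu=w_0\tag{5}$$
is contractible.

This condition does not depend on our choices. Call a ring map $W\to\mathcal R$ *normalized* if, modulo some nilpotent ideal, it induces an isomorphism $W/VW\cong\pi_0\mathcal R$. The ring scheme $\mathbb G_a$ has no nontrivial automorphisms, because a unital multiplicative polynomial is locally a power of the variable. So a normalized map satisfies (5) after enlarging $J$. The argument above applies to every such enlargement. Hence **the space of normalized maps is contractible**.

### Step 5. The fibre is a filtered Cartier–Witt divisor

By Lemma 4.2, $\nu$ is affine and faithfully flat. So $\mathcal R=W/M$ for a quasi-ideal $\partial:M\to W$ with $M$ flat and affine. Lemma 4.3 gives an exact sequence
$$0\to\bar L^\sharp\to\bar M\to VW\cong F_*W\to0.\tag{6}$$
We lift this sequence to $R$.

The positive weights of $\mathcal O(F_*W)$ are at least $p$, so $\mathcal O(\bar M)_1=\bar L^{-1}$. By flatness, $\mathcal O(M)_1$ is an invertible module $L^{-1}$. Lemma 3.2 gives a map $L^\sharp\to M$ lifting the first map of (6).

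The cobar complex of the translation action of $L^\sharp$ on $M$ reduces to the Amitsur complex of $\bar M\to F_*W$. By Lemma 2.1(b) with $n=0$, the ring of invariants is a flat lift of $\mathcal O(F_*W)$. Let $Q$ be its spectrum. Checking modulo $J$, the map $M\to Q$ is faithfully flat and $L^\sharp\times M\cong M\times_QM$. Thus $Q=M/L^\sharp$.

As a flat lift of a polynomial ring, $\mathcal O(Q)$ is polynomial. So $1\in F_*W(\bar R)$ lifts to $Q(R)$, giving a $W$-linear map $W\to Q$. Since $\mathcal O(Q)_1=0$, this map kills $\mathbb G_a^\sharp$ by Lemma 3.2. The induced map $F_*W\to Q$ is an isomorphism modulo $J$, and hence an isomorphism.

Lemma 3.2 also shows that $\partial$ carries $L^\sharp$ into $\mathbb G_a^\sharp$ by a linear map $t:L\to R$. By (6), $t\equiv0$ modulo $J$, and the induced endomorphism $\xi$ of $F_*W$ reduces to $FV=p$. So $t$ is nilpotent and $\xi$ is distinguished. We have obtained a point $\Psi(\mathcal H)\in A^{\hat{\mathcal N}}(R)$.

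### Step 6. Conclusion

By Steps 2 and 4, $\Psi$ is a fully faithful functor. It remains to show that $\Psi(\mathcal H_x)\simeq x$ naturally.

Let $\mathcal R$ be the ring stack of $\mathcal H_x$, and let $\eta:\mathcal R_x\to\mathcal R$ be the adjunction map. Take $J=t(L)$. By the proof of Proposition 2.3, $\epsilon\bar\eta$ is the projection to $\pi_0\bar{\mathcal R}_x=\mathbb G_a$. Thus $W\to\mathcal R_x\to\mathcal R$ is normalized, and $\eta$ comes from a map of flat affine quasi-ideals in $W$.

Modulo $J$, the map $\eta$ is a map of gerbes over $\mathbb G_a$. By Lemma 3.2, its effect on bands is given by a map of line bundles. By the calculation in Proposition 2.3, the dual map, tensored with $\bar R[z]$, is the effect of $\bar\eta$ on $H^1(-,\mathcal O)$. This is an isomorphism by (4) and base change.

So the map of quasi-ideals is an isomorphism modulo $J$, and hence an isomorphism. This proves Theorem A. ∎

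## 5. Proofs of Theorems B and C

*Proof of Theorem B.* Write $I=(d)$ and $\Lambda_j=\Lambda/(p,d)^j$. Theorem A gives compatible divisors $\partial:M\to W$ over the rings $\Lambda_j$, with $t\equiv0$ modulo $(p,d)$, and compatible maps $A\to\mathcal R(\Lambda_j)$.

Let $\tilde d\in W(\Lambda)$ be the image of $d$ under the $\delta$-structure map $\Lambda\to W(\Lambda)$. The two composites
$$\Lambda\to A\to\mathcal R(\Lambda_j),\qquad\Lambda\to W(\Lambda_j)\to\mathcal R(\Lambda_j)$$
both lift the projection $\Lambda\to\Lambda_1$. By Lemma 4.1 they are canonically identified. The $A$-algebra structures therefore amount to compatible elements $m\in M(\Lambda_j)$ with $\partial m=\tilde d$.

Consider the map $W\to M$ sending $1$ to $m$. On the quotients it induces a morphism of Cartier–Witt divisors, which is an isomorphism. On the subgroups it induces $u:\mathbb G_a^\sharp\to L^\sharp$ with $tu=d$. In the limit, $L$ is an invertible $\Lambda$-module and $t(L)\subset(p,d)$.

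Let $k$ be the residue field of a maximal ideal of $\Lambda$. The map $\Lambda\to W(k)$ sends $d$ to $p$ times a unit, and sends $t(L)$ into $pW(k)$. So $u$ is invertible at every maximal ideal, and $m$ is a basis of $M$.

Our point is therefore the divisor $\tilde d:W\to W$ with its tautological $A$-algebra structure, which gives prismatic cohomology. An automorphism of this point fixes $m$, so it is trivial. ∎

*Proof of Theorem C.* Every deformation of $\mathcal H_{x_0}$ is formally Hodge–Tate. By Theorem A, deformations are the lifts of $x_0$ to $A^{\hat{\mathcal N}}(R)$. These lie in the open substack $A^\Delta$.

For perfectoid $A$ we have $A^\Delta=\operatorname{Spf}A_{\rm inf}$ [BL, §3], which is formally étale over $\mathbb Z_p$. This gives (1). For (2), a lift of the divisor $p:W\to W$ is an element of $p+W(\mathfrak m)$, up to change of basis by $1+W(\mathfrak m)$. ∎

## 6. Generalized $n$-series

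We first compute the cohomology of the affine line. Over an Artinian local ring we can trivialize $L$ and $M'$, so that $t\in R$ and $\xi\in W(R)$. Put
$$\gamma_0=t,\qquad\gamma_i=w_{i-1}(\xi)\quad(i\ge1).$$
For an ordinary Cartier–Witt divisor given by $\zeta\in W(R)$, this means $\gamma_i=w_i(\zeta)$.

**Proposition 6.1.** *For $(R,\mathfrak m)$ Artinian local,*
$$\mathcal H_x(A[z])\simeq R\oplus\bigoplus_{n\ge1}\big[R\xrightarrow{\ \gamma_0\gamma_1\cdots\gamma_{v_p(n)}\ }R\big],$$
*with the two-term complexes in degrees $0,1$.*

For a prism, the summands of $H^1$ are thus the base changes of Sulyma's rings $\Lambda/I\phi(I)\cdots\phi^v(I)$.

*Proof.* By Lemma 3.3, write $D(M)=R[y_0,y_1,\dots]$ and $D(W)=R[z_0,z_1,\dots]$. The graded dual of the cobar complex computing $R\Gamma(W/M,\mathcal O)$ is $D(W)\otimes_{D(M)}R$. This is the Koszul complex of $D(W)$ on the images $f_i$ of the $y_i$.

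The primitives of weight $p^i$ on $W$ are generated by $w_i$. For $i\ge1$, those on $M$ are generated by the pullback of $w_{i-1}$ from $F_*W$. The map $\partial^*$ acts on these generators by $\gamma_i$, and in weight one by $t$. Dually, after rescaling,
$$f_0=\gamma_0z_0,\qquad f_i=\gamma_iz_i+g_i(z_0,\dots,z_{i-1})\quad(i\ge1).$$

Over the residue field $k$, the map $\partial$ is a surjection $M\to F_*W$ followed by $V$. Verschiebung is Cartier dual to Frobenius, so $D(M)$ has image $k[z_0^p,z_1^p,\dots]$. By weights,
$$(f_1,\dots,f_i)\equiv(z_0^p,\dots,z_{i-1}^p)\pmod{\mathfrak m}.$$
Hence $f_1,f_2,\dots$ is a regular sequence. Its quotient $D'$ is free on the monomials $e_n=\prod z_i^{n_i}$, where the $n_i$ are the base-$p$ digits of $n$.

The weight-$p^i$ part of $R[z_0,\dots,z_{i-1}]/(f_1,\dots,f_{i-1})$ is generated by $z_{i-1}^p$, and $g_i$ is a unit multiple of it there. So in $D'$, the element $z_{i-1}^p$ is a unit multiple of $\gamma_iz_i$. Carrying digits shows that $f_0e_{n-1}$ is a unit multiple of $\gamma_0\cdots\gamma_{v_p(n)}e_n$. The Koszul complex is equivalent to $f_0:D'\to D'$, and dualizing gives the result. ∎

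From now on, $(R,\mathfrak m)$ is a complete Noetherian local ring with perfect residue field $k$ of characteristic $p$.

**Lemma 6.2.** *Let $t\in\mathfrak m$, and let $\xi\in W(R)$ be distinguished. The pair $(t,\xi)$ comes from a compatible system of filtered Cartier–Witt divisors over the $R/\mathfrak m^j$ if and only if $\xi\in(p,[t]^p)$.*

*Proof.* If $\xi=[t]^pu+pa$, take
$$M=\{(b,c)\in W\times F_*W:Fb=uc\},\qquad\partial(b,c)=[t]b+V(ac).$$

Conversely, work over $R/\mathfrak m^j$ and push $M$ out along $\mathbb G_a^\sharp\to W$. In the resulting extension of $F_*W$ by $W$, lift $1$ to an element $e$. This is possible because $W$-torsors over affine schemes are trivial. By Lemma 3.2, the map $\mathbb G_a^\sharp\to W$, $b\mapsto be$, is multiplication by some $[c]$. So $e-[c]$ splits the extension.

Hence the inclusion $\mathbb G_a^\sharp\to W$ extends to a map $r:M\to W$. By (1), the choices of $r$ form a torsor under $W(R/\mathfrak m^j)$, so we can make them compatibly in $j$. Let $u$ be the map that $r$ induces on $F_*W$. By (1), $\partial-[t]r$ factors through a map $c\mapsto V(ac)$. Applying $F$ gives $\xi=[t]^pu+pa$. ∎

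Let $s$ be a generalized $n$-series over $R$. We use only that $s(0)=0$, that the other $s(n)$ are non-zero-divisors, and that $s(n)$ divides $s(mn)$. Assume that
$$s(mn)/s(n)\equiv m\pmod{\mathfrak m}.$$
This holds for the series $[n]_{\mathcal F}(X)$ and $[n]_{\mathcal F}(X)/X$ of a formal group law $\mathcal F$. Put $c_i=s(p^{i+1})/s(p^i)$.

The $s$-de Rham complex of [DM] is $R[z]\to R[z]dz$, with $z^n\mapsto s(n)z^{n-1}dz$. A theory over $\mathbb Z$ *realizes $s$* if its value on $\mathbb Z[z]$ is quasi-isomorphic to this complex modulo each $\mathfrak m^j$. No compatibility with products or gradings is required. Theories over other rings restrict to theories over $\mathbb Z$, so the nonexistence statements below apply to them too.

**Theorem D.**

1. *Suppose $s(1)$ is a unit. A deformation of de Rham cohomology over $k$ realizing $s$ exists if and only if some distinguished $\xi\in W(R)$ satisfies $(w_i(\xi))=(c_i)$ for all $i\ge0$. If every $R/s(n)$ is $p$-torsion-free, such a theory is unique up to unique isomorphism.*
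2. *Suppose $s(1)\in\mathfrak m$. A theory that is Hodge–Tate modulo $\mathfrak m$ and realizes $s$ exists if and only if there is such a $\xi$ in the ideal $(p,[s(1)]^p)$.*

The torsion condition in (1) is transversality in the sense of [Su, §5]. The condition in (2) implies $c_0\in(p,s(1)^p)$. This is the congruence behind the phenomenon called refraction in [Su, §1].

*Proof.* By Theorems A and C, the candidate theories come from Cartier–Witt divisors in case (1), and from filtered ones in case (2). Proposition 6.1 and Lemma 6.2 show that the conditions are sufficient. In case (1), we use that the summands of the $s$-de Rham complex with $p\nmid n$ are acyclic, and that $\xi$ reduces to a unit multiple of $p$ in $W(k)$.

For necessity, compare $H^1$ over $R_j=R/\mathfrak m^j$:
$$\bigoplus_{n\ge1}R_j/(\gamma_0\cdots\gamma_{v_p(n)})\cong\bigoplus_{n\ge1}R_j/(s(n)).$$
The nonzero summands have local endomorphism rings. By the Krull–Schmidt–Azumaya theorem, the same proper ideals occur on both sides. On each side these ideals form a chain that, by Nakayama's lemma, decreases strictly until it reaches zero. So the chains agree term by term.

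Letting $j$ grow, we obtain $(\gamma_0\cdots\gamma_v)=(s(p^{v+1}))$ in case (1), and $(\gamma_0\cdots\gamma_v)=(s(p^v))$ in case (2). Cancelling non-zero-divisors and applying Lemma 6.2 gives the stated conditions.

For uniqueness, note that $R/c_i$ embeds in $R/s(p^{i+1})$, so it is $p$-torsion-free. We claim that $\xi$ divides every $y\in W(R)$ with $w_i(y)\in(c_i)$ for all $i$. If $y=V^iy'$, then $w_i(y)=p^iy'_0$, so $y'_0=w_i(\xi)b$ for some $b\in R$. Then $y-\xi V^i[b]$ lies in $V^{i+1}W(R)$ and satisfies the same hypothesis. Iterating proves the claim.

Thus any two choices of $\xi$ divide each other. They are non-zero-divisors, since they act on the graded pieces of the $V$-filtration by the non-zero-divisors $w_i(\xi)$. So they differ by a unique unit. ∎

**Corollary E.**

(a) *Up to unique isomorphism, there is exactly one deformation of de Rham cohomology over $\mathbb Z_p[[q-1]]$ whose value on the affine line is the $q$-de Rham complex. It is the theory conjectured in [Sc] and constructed in [BS, §16].*

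(b) *Let $O$ be a $p$-torsion-free complete Noetherian local ring with residue field $k$. Let $\mathcal F$ be a formal group law over $O$ whose reduction has height $h$, with $2\le h<\infty$. No deformation of de Rham cohomology over $O[[X]]$ realizes $[n]_{\mathcal F}(X)/X$.*

(c) *No deformation of Hodge cohomology over $\mathbb Z_p[[q-1]]$ realizes the series $s(n)=q^n-1$ of the $q$-Hodge complex.*

*Proof.* For (a), apply Theorem D(1) with $\xi=1+[q]+\dots+[q]^{p-1}$.

For (b), we always have $w_1(\xi)\equiv w_0(\xi)^p$ modulo $p$. But in $k[[X]]$, the series $c_0$ has order $p^h-1$ and $c_1$ has order $p^h(p^h-1)$. This forces $h=1$.

For (c), we have $c_0\equiv(q-1)^{p-1}$ modulo $p$, so $c_0\notin(p,(q-1)^p)$. ∎

Part (b) shows that in these heights the functor proposed in [DM, Conjecture 4.3.22] cannot exist as a deformation of de Rham cohomology. Its authors had suspected that the conjecture fails.

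Wagner [Wa] ruled out functorial $q$-Hodge complexes compatible with his $q$-de Rham–Witt identifications modulo every $q^m-1$, and left other functorial structures open. Part (c) assumes an $E_\infty$-structure, which his theorem does not, but needs only the identification at $q=1$.
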